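\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notation}[lemma]{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\z}{\mathfrak z}
\newcommand{\Sc}{\mathcal S}
\newcommand{\N}{\mathcal N}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Kc}{\mathcal K}
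\newcommand{\I}{\mathcal I}
\newcommand{\Io}{\mathcal I_{\mathrm{orb}}}
\newcommand{\In}{\mathcal I_{\mathrm{nil}}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\varepsilon}

\title[Density of orbital integrals on real symmetric spaces]
{Invariant distributions on the nilpotent cone with application to
the density of orbital integrals on real symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every classical real symmetric space $G/H$ the
regular semisimple orbital integrals span a weakly dense subspace of
the $H$-invariant distributions. The same holds for all real forms of
seven of the twelve exceptional types. For an arbitrary real
symmetric pair we show that the obstruction at each step of
Harish-Chandra descent is an explicit finite dimensional space,
defined in algebraic terms. We prove that this space vanishes using
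singular supports of $D$-modules and the invariant theory of
commuting matrices.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be the group of real points of a reductive group, let
$\sigma$ be an algebraic involution of $G$, and let $H$ be an open
subgroup of the fixed group $G^\sigma$. Write $\g=\h\oplus\q$ for the
eigenspaces of $\sigma$, and let $H$ act on $X=G/G^\sigma$ or on
$X=\q$. Call an orbit \emph{regular} if it is closed and all nearby
orbits have the same dimension. Such an orbit carries an invariant
measure, called a \emph{regular orbital integral}. We say that
$(H,X)$ has the \emph{density property} if every $f\in C_c^\infty(X)$
whose regular orbital integrals vanish is annihilated by all
$H$-invariant distributions. Our main result is the following.

\begin{thmA}
Both $(H,G/G^\sigma)$ and $(H,\q)$ have the density property in each
of the following cases.
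\begin{enumerate}
\item[(i)] The pair $(G,\sigma)$ is classical and $H=G^\sigma$.
\item[(ii)] The algebraic group $G$ is connected, and every
irreducible factor of $(\g_\C,\h_\C)$ is nice or even.
\end{enumerate}
\end{thmA}

The terms are defined in \S\ref{ss:pairs}. Case (i) consists of the
symmetric spaces of the general linear groups and the full isometry
groups over $\R$, $\C$ and $\HH$, with no restriction on rank or
signature. Examples are
\[
O(p+r,q+s)/O(p,q)\times O(r,s),\qquad
Sp_{2m+2n}(\R)/Sp_{2m}(\R)\times Sp_{2n}(\R)
\]
and $GL_{2n}(\R)/Sp_{2n}(\R)$. Case (ii) includes all real and
complex pairs of types EI, EII, EIV, EV, EVIII, FI and G.

Relative characters are bi-invariant distributions, so Theorem A has
an immediate consequence for representations.

\begin{thmB}
Let $(G,H)$ be as in Theorem A, with $H=G^\sigma$. Let
$f\in C_c^\infty(G)$, and suppose that the regular orbital integrals
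of $gH\mapsto\int_Hf(gh)\,dh$ vanish. Then
$\langle\Pi(f)\ell',\ell\rangle=0$ for every Casselman--Wallach
representation $\Pi$ and all continuous $H$-invariant functionals
$\ell$ on $\Pi$ and $\ell'$ on its contragredient.
\end{thmB}

For a group acting on itself by conjugation, density is due to
Harish-Chandra \cite{HC} over $p$-adic fields and to Bouaziz
\cite{Bo} over $\R$. Harinck \cite{Ha} treated $G(\C)/G(\R)$. For
spaces of rank one see \cite{Te,vD,Oc}. Rader and Rallis \cite{RR}
studied the question for general $p$-adic symmetric spaces, where the
answer can be negative. To our knowledge, no general result was
available for real symmetric spaces of higher rank with non-compact
$H$.

Aizenbud and Gourevitch \cite{AG} introduced a weaker property,
regularity, which suffices for the study of Gelfand pairs. It asks
that certain automorphisms which preserve all closed orbits also
preserve all invariant distributions. Regularity of complex pairs was
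recently proved by Li, Xiao and Yu \cite{LXY}; see also \cite{Ge}.
Density implies regularity at once, since such an automorphism fixes
each orbital integral. In another direction, Sekiguchi \cite{Se},
Levasseur--Stafford \cite{LS} and Bellamy--Levasseur--Nevins--Stafford
\cite{BLNS} proved that for the pairs in (ii) an invariant
\emph{eigen}distribution on $\q$ is determined by its restriction to
the regular set. Most classical pairs lie outside that class.

The hypotheses of Theorem A cannot be dropped. Density can fail for a
classical pair when $H\ne G^\sigma$, and it fails for the split pair
of type FII (see \S\ref{ss:examples}). For the types EIII, EVI, EVII
and EIX we obtain an algebraic criterion, Theorem C, but we do not
decide whether it is satisfied.

\subsection{Main ingredients of the proof}
The starting point is an idea of Aizenbud and Sayag \cite{AS}. If an
invariant distribution on $\q$ and its Fourier transform both have
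nilpotent support, then its singular support consists of commuting
nilpotent pairs. By the integrability theorem, it can therefore live
only on closures of distinguished orbits. We apply this idea to
\emph{classes} of invariant distributions modulo limits of orbital
integrals. Descent shows that such a class has nilpotent support, and
we prove the same for its Fourier transform.

Two more ingredients are needed, because for most classical pairs the
distinguished orbits cannot be excluded. The first is an automatic
continuity theorem for invariant functionals on polynomial multiples
of a Gaussian (Theorem \ref{t:auto}). It identifies the space of
classes with the dual of a torsion submodule $T$ of a finitely
generated module over the invariant polynomials. The second is the
reducedness of certain rings of invariants of commuting matrices
(Proposition \ref{p:reduced}), which forces $T=0$.

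Testing invariant distributions against Gaussians is familiar from
the theory of dual pairs \cite{KuR}, and it is used for complex
classical pairs in \cite{LXY}. Our reducedness statement extends to
two commuting involutions results proved for one involution in
\cite{NP}, following \cite{Va,CN}.

\subsection{Structure of the paper}
Section \ref{s:prel} recalls descent, defines $T$, and reduces
Theorem A to two statements, Theorems C and D. In Section
\ref{s:dist} we prove automatic continuity and Theorem C, which says
that $T$ is the obstruction to density. In Section \ref{s:van} we
prove Theorem D, which says that $T=0$ for the pairs in Theorem A.

\section{Preliminaries}\label{s:prel}

\subsection{Symmetric pairs}\label{ss:pairs}

\begin{definition}
The pair $(G,\sigma)$ is \textbf{classical} if
$G=\{g\in\A:g^\dagger g=1\}$, where $\A$ is a finite dimensional
semisimple real algebra with an anti-involution $\dagger$, and
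$\sigma$ comes from an involutive automorphism of $\A$ commuting with
$\dagger$.
\end{definition}

General linear groups occur when $\dagger$ exchanges two factors of
$\A$.

\begin{definition}
Let $m_\alpha$ be the multiplicities of the restricted roots of a
complex symmetric pair. The pair is \textbf{nice} if
$m_\alpha+m_{2\alpha}\le2$ for all $\alpha$. It is \textbf{even} if
all $m_\alpha$ are even.
\end{definition}

\subsubsection{Descendants}
Let $x\in X$ have a closed orbit. Put $s=x$ if $X=\q$, and
$s=g\sigma(g)^{-1}$ if $x=gG^\sigma$. Then $s$ is semisimple, the
stabilizer of $x$ is the centralizer $H_s$, and the normal space to
the orbit is $\q_s$; see \cite[\S7]{AG}. The pair $(G_s,H_s)$ is
called a \textbf{descendant}.

A descendant of a classical pair is classical: replace $\A$ by the
centralizer of $s$. In case (ii) of Theorem A, the element $s$ lies
in a complex Cartan subspace or in the corresponding torus \cite{Ri}.
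Hence the restricted roots of the descendant are among the original
ones, with the same multiplicities. So its factors are again nice or
even.

\subsubsection{Basic tools}

\begin{lemma}\label{l:descent}
Let $X$ be $G/G^\sigma$, $\q$, or the complement of the nilpotent
cone in $\q$. If $(H_s,\q_s)$ has the density property for every
closed orbit in $X$, then so does $(H,X)$.
\end{lemma}

\begin{proof}
We use Luna's slice theorem over $\R$; see \cite{Lu} and
\cite[\S2.3]{AG}. A closed orbit $Hx$ has a neighborhood
$H\times^{H_s}U$, where $U\subset\q_s$ is the preimage of an open
subset of the categorical quotient of $\q_s$. This neighborhood is
open and closed in the preimage of an open subset of the categorical
quotient of $X$, and regular orbits correspond to regular orbits.

In particular, the neighborhood supports a smooth invariant function
$\rho\ge0$ with $\rho(x)>0$. Every orbit closure contains a closed
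orbit, so the sets $\{\rho>0\}$ cover $X$. Finitely many of the
functions $\rho$ then give an invariant partition of unity on the
support of a given test function $f$. Thus we may assume that $f$ is
supported in one neighborhood $H\times^{H_s}U$.

Lift $f$ to $C_c^\infty(H\times U)$ and integrate over $H$, obtaining
$f_s\in C_c^\infty(U)$. Frobenius descent matches invariant
distributions $\xi$ on the neighborhood with $H_s$-invariant
distributions $\xi_s$ on $U$, in such a way that $\xi(f)=\xi_s(f_s)$.
It matches orbital integrals with orbital integrals. After
multiplication by an invariant cutoff function, $\xi_s$ extends to
$\q_s$, and the hypothesis applies.
\end{proof}

\begin{lemma}\label{l:trivial}
Let $H'$ be a normal subgroup of finite index in $H$. Density for
$(H',X)$ implies density for $(H,X)$. Density for $(H,X)$ implies
density for $(H,\R^k\times X)$, with the trivial action on $\R^k$.
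\end{lemma}

\begin{proof}
For the first claim, sum the translates of $f$ over $H/H'$. For the
second, convolve $f$ along $\R^k$ with an approximate identity
$\phi$. Then
$\xi(\phi*f)=\int\xi\bigl(\phi(\cdot-c)\otimes f(c,\cdot)\bigr)dc=0$.
\end{proof}

\subsection{Notations on the tangent space}\label{ss:tangent}
From now on, unless a pair from Theorem A is under discussion, $\g$
is semisimple, $\q\ne0$, and $H$ is an open subgroup of
$\operatorname{Aut}(\g)^\sigma$.

\begin{notation}
Fix a Cartan involution $\theta$ commuting with $\sigma$. Write
$\h^\pm$ and $\q^\pm$ for its eigenspaces, and put $K=H^\theta$, so
that $H=K\exp\h^-$. Let $(u,v)=-\kappa(u,\theta v)$, where $\kappa$
is the Killing form. For $a\in\g_\C$ put $a^*=-\theta\bar a$; thus
$\ad a^*$ is the adjoint of $\ad a$.

Let $\m$ be the ideal of $\C[\q]^H$ spanned by the homogeneous
elements of positive degree. Choose real homogeneous generators
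$P_1,\dots,P_r$ of $\m$, and put $\pi=(P_1,\dots,P_r):\q\to\R^r$. The
zero set of $\m$ in $\q_\C$ is the nilpotent cone $\N_\C$, a finite
union of complex orbits \cite{KR}. Put $\N=\N_\C\cap\q$.

Let $\Sc$ be the Schwartz space of $\q$, and let $\I=(\Sc^*)^H$.
\end{notation}

\begin{lemma}\label{l:normal}
Let $a,b\in\g_\C$ satisfy $[a,b]=0$ and $[a,a^*]+[b,b^*]=0$. Then
$a,b,a^*,b^*$ commute, and their span consists of semisimple
elements.
\end{lemma}

\begin{proof}
For any matrices we have
\[
\|[a,a^*]+[b,b^*]\|^2=\|[a,a^*]\|^2+\|[b,b^*]\|^2
+2\|[a,b^*]\|^2-2\|[a,b]\|^2
\]
in the Hilbert--Schmidt norm. Apply this in the adjoint
representation. The span is abelian and $*$-stable, so its elements
act by normal operators.
\end{proof}

The second equation in the lemma says that $(a,b)$ is a critical
point of the norm on its orbit. It therefore holds at a point of
minimal norm in the closure of an $H_\C$-orbit in $\q_\C\times\q_\C$,
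and also of a $K_\C$-orbit in $\q^+_\C\times\q^-_\C$.

The next lemma lets us pass between $C_c^\infty(\q)$ and $\Sc$.
Compare \cite[\S4]{AG}.

\begin{lemma}\label{l:temp}
Let $g\in C_c^\infty(\R^r)$.
\begin{enumerate}
\item[(i)] If $\xi$ is an invariant distribution on $\q$, then
$(g\circ\pi)\xi$ is tempered.
\item[(ii)] For $f\in\Sc$ there is $f'\in C_c^\infty(\q)$ with
$\xi(f')=\xi((g\circ\pi)f)$ for all $\xi\in\I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $Z=\pi^{-1}(\operatorname{Supp}g)$. The directions of large
points of $Z$ approach $\N$, and every $H$-orbit in $\N$ has $0$ in
its closure. By compactness of the sphere there are
$h_1,\dots,h_l\in H$ and smooth functions $\lambda_1,\dots,\lambda_l$
with the following properties. Each $\lambda_i$ vanishes on the unit
ball and is homogeneous of degree $0$ near infinity. On its support,
$|h_iu|\le|u|/2$. Finally, $\lambda_0=1-\sum\lambda_i$ vanishes on
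$Z$ outside a ball.

Put $Sf=\sum h_i(\lambda_if)$. This operator preserves functions
supported in $Z$, and for $j\geq1$
\[
\|S^jf\|_{C^k}\le C_k^j\,\|f\|_{C^k(\{|u|\ge2^{j-1}\})}.
\]
Hence $f'=\lambda_0\sum_{j\ge0}S^j((g\circ\pi)f)$ defines a
continuous map from $\Sc$ to smooth functions supported in a fixed
ball. For compactly supported $f$ the sum is finite, and telescoping
gives $\xi(f')=\xi((g\circ\pi)f)$ for every invariant $\xi$. Both
claims follow.
\end{proof}

In particular the orbital integral $\mu_a$ of a regular element $a$
is a tempered measure.

\begin{notation}
Let $\Kc\subset\Sc$ be the common kernel of the $\mu_a$. Let
$\Io\subset\I$ be the annihilator of $\Kc$, that is, the weak closure
of the span of the $\mu_a$.
\end{notation}

\subsection{Gaussian coinvariants}

\begin{definition}
Let $\Pc=\C[\q]e^{-(u,u)/2}$, a dense subspace of $\Sc$. Put
\[
M=\Pc\Big/\Big(\h\Pc+\sum_{k\in K}(k-1)\Pc\Big),\qquad
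T=\{v\in M:\m^jv=0\text{ for some }j\}.
\]
Let $B$ be the ring of $K$-invariant functions on the \emph{scheme}
\[
\{(x,y)\in\q^+_\C\times\q_\C^-:[x,y]=0\}.
\]
\end{definition}

Restriction to $\Pc$ embeds $\I$ in the algebraic dual $M^*$. Each
$\mu_a$ vanishes on $T$, since $P_i\mu_a=P_i(a)\mu_a$ and
$\pi(a)\ne0$.

\begin{lemma}\label{l:fg}
The $\C[\q]^H$-module $M$ is finitely generated. In particular $T$ is
finite dimensional.
\end{lemma}

\begin{proof}
Filter $\Pc$ by the degree of the polynomial factor. On the
associated graded space, $Y\in\h^-$ acts as multiplication by the
quadratic form $\pm([Y,u],u)$. For $u=x+y$ these forms span the
coordinates of $[x,y]$. So $\operatorname{gr}M$ is a quotient of $B$.
By Lemma \ref{l:normal}, the only closed $K_\C$-orbit of commuting
pairs with $x+y$ nilpotent is $0$. Thus $B/\m B$ is finite
dimensional, and the graded Nakayama lemma applies.
\end{proof}

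Theorem A rests on the following two statements.

\begin{thmC}
Assume that $(H,\q\setminus\N)$ has the density property. Then
restriction to $T$ induces an isomorphism $\I/\Io\cong T^*$. Moreover
$(H,\q)$ has the density property if and only if $T=0$.
\end{thmC}

\begin{thmD}
Let $(G,H)$ be a classical pair with $H=G^\sigma$, or a pair whose
complex irreducible factors are nice or even. Suppose that
$\q'=\q\cap[\g,\g]$ is non-zero. Then $T=0$ for the action of $H$ on
$\q'$.
\end{thmD}

\begin{corollary}
Theorems C and D imply Theorem A.
\end{corollary}

\begin{proof}
Let $(G,H)$ belong to one of the two classes in Theorem D, and let
$\z\subset\q$ be an $H$-stable subspace of the center of $\g$. We
prove density for $(H,\z\oplus\q')$ by induction on $\dim\q'$.

Let $H'$ be the kernel of the action of $H$ on $\z$. It has finite
index. By Lemma \ref{l:trivial} it suffices to treat $(H',\q')$. In
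the second class we may replace $H$ by $H'$. In the classical case
$H$ and $H'$ have the same image in $GL(\q')$, because the only
factors of $G$ that act non-trivially on the center are forms of
$O_2$, and these act trivially on $\q'$. So it suffices to treat
$(H,\q')$, and we may assume $\q'\ne0$.

The induction hypothesis applies to the normal space at each non-zero
semisimple element of $\q'$. Lemma \ref{l:descent} gives density on
$\q'\setminus\N$, and Theorems C and D give it on $\q'$. This
completes the induction. A last application of Lemma \ref{l:descent}
gives density on $G/G^\sigma$.
\end{proof}

\subsection{Invariant differential operators}

\begin{notation}
Let $D$ be the algebra of polynomial differential operators on $\q$.
Let $\Eu$ be the Euler vector field, and let $R=D^H/(D\h)^H$. The
algebra $R$ acts on $M^*$ and preserves $\I$.
\end{notation}

\begin{lemma}\label{l:euler}
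In any $R$-module, a vector killed by a power of $\m$ is killed by a
non-zero polynomial in $\Eu$.
\end{lemma}

\begin{proof}
Filter $R/R\m^k$ by order. The associated graded space is a quotient
of the ring of invariants of the scheme
$\{(u,v)\in\q_\C^2:[u,v]=0,\ \m^k(u)=0\}$. By Lemma \ref{l:normal},
$u=0$ on every closed orbit in this scheme. So invariants of bidegree
$(j,j)$ with $j>0$ are nilpotent. The invariants of bidegrees $(j,j)$
form a finitely generated algebra, which is therefore finite
dimensional. Hence the powers of $\Eu$ are linearly dependent in
$R/R\m^k$.
\end{proof}

\section{Invariant distributions modulo orbital integrals}
\label{s:dist}

\subsection{Automatic continuity}

\begin{theorem}\label{t:auto}
Let $\xi\in M^*$. If $\m^k\xi\subset\I$ for some $k$, then
$\xi\in\I$.
\end{theorem}

\begin{proof}
Otherwise $M^*/\I$ contains a non-zero vector killed by $\m$. The
space of such vectors is stable under $\Eu$, so by Lemma
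\ref{l:euler} it contains an eigenvector. It is thus enough to show
that $\xi\in M^*$ is tempered whenever all $P_i\xi$ and
$(\Eu-c)\xi$, for some $c\in\C$, are tempered.

\emph{Step 1: Hermite expansions.} Use orthonormal coordinates $u_j$
on $\q$. Identify $\Pc$ with the Fock space $\C[z]=\bigoplus\Pc_n$,
graded by degree, in which $\partial_j=\partial/\partial z_j$ is
adjoint to $z_j$ and
\[
u_j=(\partial_j+z_j)/\sqrt2,\qquad
\partial/\partial u_j=(\partial_j-z_j)/\sqrt2 .
\]
A functional on $\Pc$ is a formal series $\xi=\sum\xi_n$ with
$\xi_n\in\Pc_n$. It is tempered if and only if $\|\xi_n\|$ has
polynomial growth.

The vector field given by a symmetric matrix with quadratic form $q$
becomes $\frac12(q(\partial)-q(z))$, up to an additive constant. Let
$q$ run over the form $(u,u)$ and the forms $([Y,u],u)$, for $Y$ in a
basis of $\h^-$. Our assumptions give
\begin{equation}\label{e:rec}
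q(\partial)\xi_{n+2}=q(z)\xi_{n-2}+c_q\xi_n+\zeta_{q,n},
\end{equation}
with constants $c_q$ and tempered series $\zeta_q$. Choose $N\ge1$
such that the components of all $\zeta_q$ and $P_i\xi$ are
$O((n+1)^{N-1})$. Put
\[
\alpha_n^2=\sum_q\|q(\partial)\xi_n\|^2,\qquad
\beta_n=\max\{(n+1)^N,\alpha_0,\dots,\alpha_n\}.
\]
In Step 3 we will prove that
\begin{equation}\label{e:ell}
(n+1)\|\xi_n\|\le C\beta_n\quad\text{for all }n.
\end{equation}

\emph{Step 2: \eqref{e:ell} implies the theorem.} The commutator
$[q(\partial),q(z)]$ has norm $O(n)$ on $\Pc_n$. So
$\|q(z)v\|^2=\|q(\partial)v\|^2+O(n)\|v\|^2$ for $v\in\Pc_n$. From
\eqref{e:rec} and \eqref{e:ell} we get, for large $n$,
\[
\alpha_{n+2}\le\bigl(\alpha_{n-2}^2+C_1n\|\xi_{n-2}\|^2\bigr)^{1/2}
+C_1\|\xi_n\|+C_1n^{N-1}\le(1+C_2/n)\beta_n .
\]
Hence $\beta_{n+1}\le(1+C_3/n)\beta_n$. So $\beta_n$ has polynomial
growth, and so does $\|\xi_n\|$.

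\emph{Step 3: proof of \eqref{e:ell}.} Suppose that it fails. Since
$\beta_n$ is non-decreasing, there is a sequence of indices
$n\to\infty$ along which
\[
(n+1)\|\xi_n\|=\max_{l\le n}\,(l+1)\|\xi_l\|,\qquad
\frac{\beta_n}{(n+1)\|\xi_n\|}\to0 .
\]
Fix a non-principal ultrafilter on this sequence. For $k\in\mathbb Z$
let $\mathcal H_k$ be the Hilbert ultraproduct of the spaces
$\Pc_{n+k}$, and let $\mathcal H$ be the Hilbert sum of the
$\mathcal H_k$. The operators $z_j/\sqrt n$ and $\partial_j/\sqrt n$
induce bounded operators $Z_j$ and $Z_j^*$ on $\mathcal H$. They all
commute, and $\sum Z_jZ_j^*=1$. For $k\le0$ the vectors
$\xi_{n+k}/\|\xi_n\|$ define $v_k\in\mathcal H_k$, and $\|v_0\|=1$.

By the spectral theorem, the closed subspace generated by the $v_k$
under the $Z_j$ and $Z_j^*$ is a direct integral over the unit sphere
of $\q_\C$, with $Z_j$ acting by the coordinate $z_j$. Write $z=x+y$
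with $x\in\q_\C^+$ and $y\in\q^-_\C$. Each $v_k$ is killed by the
functions $q(\bar z)$, because $\alpha_{n+k}\le\beta_n$. It is also
killed by the functions $([Y,z],\bar z)$ for $Y\in\h^+$, because each
$\xi_l$ is $K$-invariant. Thus for almost every $z$ we have
\[
[x,y]=0,\qquad[x,x^*]+[y,y^*]=0,\qquad(z,z)=0 .
\]
For such $z$ and any $t\in\C$, the element $\bar z+tz$ is semisimple
by Lemma \ref{l:normal}. It is non-zero, since $(\bar z+tz,z)=1$. So
it is not nilpotent. Hence the polynomials
\[
P_i(\bar z+tz)=\sum_lP_{i,l}(z)\,t^l,\qquad i=1,\dots,r,
\]
generate the unit ideal of $\C[t]$.

Now take the component of degree $n+k-\deg P_i$ of $P_i\xi$, divide
it by $n^{(\deg P_i)/2}\|\xi_n\|$, and pass to the limit. This gives
\[
\sum_lP_{i,l}(z)\,v_{k-2l}(z)=0\qquad(k\le0)
\]
for almost every $z$. If $t$ acts by the shift, the sequence
$(v_0(z),v_{-2}(z),\dots)$ is therefore killed by the unit ideal of
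$\C[t]$. So $v_0=0$, a contradiction.
\end{proof}

\begin{notation}
Let $\In=\bigcup_k(M/\m^kM)^*$. By Theorem \ref{t:auto} it is
contained in $\I$. Let $\Sc_0\subset\Kc$ be the common kernel of the
elements of $\I$.
\end{notation}

\begin{corollary}\label{c:closed}
The subspace $\m^k\Sc+\Sc_0$ is closed and of finite codimension in
$\Sc$.
\end{corollary}

\begin{proof}
Let $Q_1,\dots,Q_l$ generate $\m^k$, and consider the map
$(f_i)\mapsto\sum Q_if_i$ from $(\Sc/\Sc_0)^l$ to $\Sc/\Sc_0$. Its
transpose is $\xi\mapsto(Q_i\xi)$. By Theorem \ref{t:auto}, the image
of the transpose consists of the tuples in $\I^l$ which annihilate
the kernel of the corresponding map $M^l\to M$. This set is weakly
closed. So the original map has closed range, by the closed range
theorem for Fr\'echet spaces \cite[IV.7.7]{Sch}. The annihilator of
the range is $(M/\m^kM)^*$, which is finite dimensional.
\end{proof}

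\subsection{Proof of Theorem C}
Put $W=\I/\Io$. Fix $\chi\in C_c^\infty(\R^r)$ equal to $1$ near $0$,
and put $\chi_t(u)=\chi(\pi(u)/t)$ for $t>0$.

\emph{Step 1: we have $\xi-\chi_t\xi\in\Io$ for all $\xi\in\I$, and
$W$ is an $R$-module.}
Let $f\in\Kc$ and $g\in C_c^\infty(\R^r\setminus0)$. Apply Lemma
\ref{l:temp}(ii) to $f$, with a cutoff equal to $1$ on the support of
$g$, to get $f'$. The function $(g\circ\pi)f'$ lies in
$C_c^\infty(\q\setminus\N)$ and its regular orbital integrals vanish.
By hypothesis, $\xi((g\circ\pi)f)=\xi((g\circ\pi)f')=0$. So
$\xi(\chi_tf)$ is independent of $t$, and it tends to $\xi(f)$ as
$t\to\infty$.

If $d\in D^H$, then $\chi_t\,d\mu_a=0$ for small $t$. Hence
$d\mu_a\in\Io$, and $\Io$ is stable under $R$.

\emph{Step 2: we have $\I=\Io+\In$.}
Let $\xi\in\I$, and let $k$ exceed the order of $\xi$ as a tempered
distribution. If $p$ is a monomial of degree $k$ on $\R^r$, then
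$p(w)\chi(w/t)\to0$ in $C^{k-1}$ as $t\to0$. So $\xi(\chi_tf)\to0$
for $f\in\m^k\Sc$. By Step 1, $\xi$ vanishes on
$\Kc\cap(\m^k\Sc+\Sc_0)$. By Corollary \ref{c:closed}, $\xi|_\Kc$
extends to a continuous functional on $\Sc/(\m^k\Sc+\Sc_0)$. This
functional belongs to $\In$.

\emph{Step 3: the Fourier transform preserves $\Io$.}
We define the Fourier transform by the Killing form. For regular $a$
there are $i$ and $c\ne0$ with
$P_i(\partial)\widehat{\mu_a}=c\,\widehat{\mu_a}$, where
$P_i(\partial)$ now denotes the invariant constant coefficient
operator on $\q$. By Step 2 and Lemma \ref{l:euler}, the class of
$\widehat{\mu_a}$ in $W$ is a finite sum of generalized eigenvectors
of $\Eu$. The operator $P_i(\partial)$ lowers eigenvalues by
$\deg P_i$, so this class is zero.

\emph{Step 4: a fixed power of $\m$ kills $W$.}
By Steps 2 and 3, both $Q(u)=\kappa(u,u)$ and $Q(\partial)$ act
locally nilpotently on $W$. Together with $\Eu+\frac12\dim\q$ they
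span a copy of $\mathfrak{sl}_2$. So $W$ is a sum of finite
dimensional $\mathfrak{sl}_2$-modules, and the eigenvalues of $\Eu$
on $W$ are real and symmetric about $-\frac12\dim\q$.

On the other hand, an eigenvector of $\Eu$ in $\In$ can be multiplied
by a homogeneous invariant so as to give a non-zero vector in the
finite dimensional space $(M/\m M)^*$. Thus the real parts of the
eigenvalues on $\In$ are bounded above. The eigenvalues on its
quotient $W$ are therefore bounded on both sides, and the claim
follows.

\emph{Step 5: conclusion.}
Restriction to $T$ defines a map $W\to T^*$. It is onto, since
$T\cap\m^lM=0$ for large $l$ by the Artin--Rees lemma. By Step 2, an
element of its kernel is represented by some $\xi\in(M'/\m^kM')^*$,
where $M'=M/T$.

The ideal $\m$ is not an associated prime of $M'$, so some $P\in\m$
acts injectively on $M'$. Replacing $P$ by a power, we may assume
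that $PW=0$. For large $l$ we have $PM'\cap\m^lM'\subset P\m^kM'$.
Hence $\xi=P\xi'$ for some $\xi'\in(M'/\m^lM')^*\subset\I$. So
$\xi\in\Io$, and $W\cong T^*$.

If $W=0$, density for $(H,\q)$ follows from Lemma \ref{l:temp}(i).
Conversely, if density holds on $\q$, the argument of Step 1 works
for every $g\in C_c^\infty(\R^r)$ and gives $W=0$. \qed

\section{Vanishing of the obstruction}\label{s:van}

\subsection{Distinguished nilpotent orbits}
A nilpotent element $e\in\q_\C$ is \textbf{distinguished} if its
centralizer $\q_\C^e$ consists of nilpotent elements. Complete such
an $e$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\h_\C$ and
$f\in\q_\C$. Let $-\lambda_j\le0$ be the eigenvalues of $\ad h$ on
$\q_\C^f$.

\begin{proposition}\label{p:robust}
If every complex irreducible factor is nice or even, then $T=0$.
\end{proposition}

We deduce this from the next lemma. It is the argument of
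\cite[\S3]{AS}, applied to an abstract $D$-module and combined with
the homogeneity computation of \cite{Se}. For nice pairs this route
goes back to \cite{LS}.

\begin{lemma}\label{l:dist}
Let $H$ be connected. If $R$ has a finite dimensional module $V\ne0$,
then there is a distinguished $e$ with
$\sum_j(\lambda_j+2)\le\dim\q$.
\end{lemma}

\begin{proof}
The equivariant $D$-module $(D/D\h)\otimes_RV$ is generated by its
space of invariants, which is $V$. Let $L$ be a simple quotient. Then
$L^H$ is non-zero and finite dimensional. Since $\Eu$ has finitely
many eigenvalues on $L^H$, high powers of the $P_i$ and of the
$P_i(\partial)$ kill $L^H$. So the singular support of $L$ satisfies
\[
SS(L)\subset\{(u,v)\in\N_\C\times\N_\C:[u,v]=0\}.
\]
Choose $e$ whose orbit is open in the support of $L$. Over this
orbit, $SS(L)$ lies in the conormal bundle, which is irreducible and
Lagrangian. By the integrability theorem \cite{Gab}, $SS(L)$ is
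co-isotropic, so it contains this bundle. Hence $e$ is distinguished.

The transversal slice $S=e+\q_\C^f$ meets the support only at $e$. So
the restriction of $L$ to $S$ is a sum of $\delta$-modules at $e$.
Since $L$ is simple, $L^H$ embeds in this restriction. In suitable
linear coordinates $t_j$ on $S$, the field $\Eu$ equals
$\sum(1+\lambda_j/2)t_j\partial_{t_j}$ modulo the vector field of
$h$. Thus all eigenvalues of $\Eu$ on $L^H$ are at most
$-\sum(1+\lambda_j/2)$. But $\Eu+\frac12\dim\q$ is a multiple of
$[Q(\partial),Q]$, so its trace on $L^H$ is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:robust}]
The module $M$ for $H$ is a direct summand of the module for the
identity component of $H$. So we may assume that $H$ is connected. If
$d\in D^H$ has order $j$, then $\m^{k+j}d\subset D^H\m^k$. Hence $T$
is $D^H$-stable and $T^*$ is a finite dimensional $R$-module. It
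suffices to show that the algebra $R$ of an irreducible nice or even
complex pair has no non-zero finite dimensional module.

For a nice pair, every distinguished element satisfies
$\sum(\lambda_j+2)>\dim\q$ by \cite[\S6]{Se}, and Lemma \ref{l:dist}
applies. For an even pair we use the results stated in
\cite[\S1]{BLNS}. The radial part map sends $R$ onto a spherical
Cherednik algebra with parameters $m_\alpha/2$. For integral
parameters this algebra is simple and the map is an isomorphism. A
simple infinite dimensional algebra has no non-zero finite
dimensional module.
\end{proof}

\subsection{Invariants of commuting Hermitian operators}
For the remaining classical pairs, $R$ can have finite dimensional
modules. For example, for $(Sp_4(\R),Sp_2(\R)\times Sp_2(\R))$ the
invariant measure on the cone $\det=0$ in $\q=\mathrm{Mat}_2(\R)$ is
proportional to its Fourier transform. We use instead the following
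criterion.

\begin{lemma}\label{l:laplace}
If $B$ is reduced, then $T=0$.
\end{lemma}

\begin{proof}
Let $0\ne v\in T$. Represent $v$ by $p(u)e^{-(u,u)/2}$ with $p$ of
the least possible degree $n$. We may take $p$ to be $K$-invariant.
Let $p_n$ be its leading form.

Let $a$ be a regular element of a $\theta$-stable Cartan subspace of
$\q$. The norm on $Ha$ attains its minimum exactly on $Ka$ \cite{RS}.
Therefore
\[
p_n(a)=\lim_{t\to\infty}
\frac{\int t^{-n}p(tu)\,e^{-t^2(u,u)/2}\,d\mu_a(u)}
{\int e^{-t^2(u,u)/2}\,d\mu_a(u)}=0,
\]
because $\mu_{ta}(v)=0$. So $p_n$ vanishes on the complexification of
every $\theta$-stable Cartan subspace.

By Lemma \ref{l:normal}, every closed $K_\C$-orbit of commuting pairs
contains a pair $(x,y)$ whose real and imaginary parts commute. These
lie in a maximal $\theta$-stable abelian subspace of $\q$, which is a
Cartan subspace. As $B$ is reduced, $p_n=0$ in $B$. The proof of
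Lemma \ref{l:fg} now lets us lower the degree of $p$, a
contradiction.
\end{proof}

\begin{notation}\label{n:data}
Let $E$ be a positive definite Hermitian space over
$\DD\in\{\R,\C,\HH\}$. Let $\eps$ be a unitary operator with
$\eps^2=1$; for $\DD=\HH$ we also allow $\eps^2=-1$. We consider
pairs $(x,y)$ of Hermitian operators that anticommute with $\eps$.

We may also be given an operator $\eta$, unitary or (for $\DD=\C$)
antiunitary, with $\eta^2=\pm1$. We assume that $\eta$ commutes with
$\eps$, or that $\DD=\HH$ and it anticommutes with $\eps$. In the
presence of $\eta$ we require $\eta x=x\eta$ and $\eta y=-y\eta$, and
we put $\eta'=\eps\eta$.

Let $B_E$ be the real algebra of functions on the scheme $[x,y]=0$
that are invariant under the centralizer of $\eps$ and $\eta$ in
$U(E)$. For a $\DD$-subspace $V$ put
$\tau_V=\operatorname{tr}_\R(\,\cdot\,|_V)/\dim_\R\DD$, and let
$\tau=\tau_E$. Dimensions are taken over $\DD$.
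\end{notation}

\begin{proposition}\label{p:reduced}
The algebra $B_E$ is reduced.
\end{proposition}

\begin{proof}
We find a set of monomials that spans $B_E$ and is linearly
independent on actual commuting pairs.

\emph{Step 1: generators.} Let $\Gamma$ be the finite group generated
by $\eps$, $\eta$ and the standard units of $\DD$. Our centralizer is
the centralizer of $\Gamma$ in the orthogonal group of the real space
$E$. The tuple of elements of $\Gamma$ has a closed orbit under the
complex orthogonal group. So Procesi's theorem on orthogonal
invariants of matrices \cite{Pr} shows, by restriction, that $B_E$ is
generated by the $\tau(\gamma x^ay^b)$ with $\gamma\in\Gamma$ and
$a+b>0$.

Such a trace is zero if an element of $\Gamma$ anticommutes with
$\gamma x^ay^b$. By cyclicity it is zero if $a>0$ and $\gamma$
anticommutes with $x$, or if $b>0$ and $\gamma$ anticommutes with
$y$. In the other cases, transposition shows that it is zero if
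$\gamma^2=-1$. The following traces remain:
\begin{itemize}
\item $p_{a,b}=\tau(x^ay^b)$, where $a+b$ is even, and both $a$ and
$b$ are even if $\eta$ is present;
\item $\tau(\eta x^a)$, if $\eta$ is a $\DD$-linear involution;
\item $\tau(\eta'y^b)$, if $\eta'$ is a $\DD$-linear involution.
\end{itemize}
In the last two the exponent is even if $\eps$ and $\eta$ commute,
and odd otherwise. Here a $\C$-linear $\eta$ is normalized by
$\eta^2=1$.

The \emph{size} of $E$ is the vector of dimensions of its
$\Gamma$-isotypic components. It determines $(E,\eps,\eta)$ once the
relations among these operators are fixed. We attach to each
generator a vector of the same kind, its \emph{cost}. Without $\eta$
there are two cases:
\begin{enumerate}
\item[1.] $\eps^2=1$, and each $p_{a,b}$ costs $(1,1)$;
\item[2.] $\eps^2=-1$, and each $p_{a,b}$ costs $2$.
\end{enumerate}
With $\eta$, up to exchanging $(x,\eta)$ and $(y,\eta')$, there are
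seven more. In cases 3--6 the operators $\eps,\eta$ commute, and in
cases 7--9 they anticommute:
\begin{enumerate}
\item[3.] $\eps^2=\eta^2=1$ and $\eta$ is linear;
\item[4.] $\eps^2=1$, $\eta^2=-1$, and either $\DD=\R$ or $\eta$ is
antilinear;
\item[5.] $\eps^2=1$, and either $\eta$ is antilinear with
$\eta^2=1$, or $\DD=\HH$ and $\eta^2=-1$;
\item[6.] $\eps^2=-1$, $\eta^2=1$;
\item[7.] $\eps^2=\eta^2=1$;
\item[8.] $\eps^2=-1$, $\eta^2=1$;
\item[9.] $\eps^2=\eta^2=-1$.
\end{enumerate}
The isotypic components are the eigenspaces of $\eps$ in cases 1, 4
and 5, those of $\eta$ in case 6, and the joint eigenspaces of
$(\eta,\eta')$ in case 3. In the other cases there is one component.
Put $e_\pm=(1\pm\eta)/2$ and $e'_\pm=(1\pm\eta')/2$. The table lists
the generators and their costs, for $a,b\ge1$.
\[
\begin{array}{c|ll|ll|c}
&\multicolumn{2}{c|}{\text{in }x\text{ alone}}
&\multicolumn{2}{c|}{\text{in }y\text{ alone}}&p_{2a,2b}\\ \hline
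3&\tau(e_+x^{2a})&(1,1,0,0)&\tau(e'_+y^{2b})&(1,0,1,0)&(1,1,1,1)\\
 &\tau(e_-x^{2a})&(0,0,1,1)&\tau(e'_-y^{2b})&(0,1,0,1)&\\
4&p_{2a,0}&(2,2)&p_{0,2b}&(2,2)&(2,2)\\
5&p_{2a,0}&(1,1)&p_{0,2b}&(1,1)&(2,2)\\
6&\tau(e_+x^{2a})&(2,0)&p_{0,2b}&(1,1)&(2,2)\\
 &\tau(e_-x^{2a})&(0,2)&&&\\
7&\tau((\eta x)^a)&2&p_{0,2b}&2&4\\
8&\tau((\eta x)^a)&2&\tau((\eta'y)^b)&2&4\\
9&p_{2a,0}&2&p_{0,2b}&2&4
\end{array}
\]
Call a monomial in the generators \emph{admissible} if the sum of the
costs of its factors is at most the size of $E$ in every coordinate.

\emph{Step 2: a reduction rule.} Let $F_j$ be the span of the
products of at most $j$ generators. Let $L$ be a linear space of
polynomials in $x,y,\eps,\eta$ with no term of degree $0$ in $(x,y)$.
Suppose that $L$ preserves a subspace $V$ whose projector lies in the
span of $\Gamma$, and let $\tau'$ be a non-zero multiple of $\tau_V$.
Say that $(L,\tau')$ \emph{has rank at most $n$} if
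\[
\exp\tau'\log(1+ta)\ \text{ has degree at most $n$ in $t$,
for all }a\in L .
\]
Assume this. Let $s,\alpha\in L$ with $\tau'(\alpha)=0$, and let
$k+2l>n$. Then the coefficient of $t^ku^{2l}$ in
$\exp\tau'\log(1+ts+u\alpha)$ is zero. Give $t$ weight $1$ and $u$
weight $\frac12$. We have
\[
\tau'\log(1+ts+u\alpha)=t\tau'(s)-\tfrac12u^2\tau'(\alpha^2)
+(\text{terms of weight}>1),
\]
and every coefficient is a linear combination of generators. Hence
\begin{equation}\label{e:red}
\tau'(s)^k\,\tau'(\alpha^2)^l\in F_{k+l-1}.
\end{equation}

We use this with $\alpha=wh$, where $w$ is a fixed monomial and
$h\in\R[x^2,y^2]$. The space $F_{k+l-1}$ is graded. In each degree,
\eqref{e:red} is a polynomial condition on finitely many coefficients
of $h^2$. Every power series with positive constant term is a square,
so we may replace $h^2$ by an arbitrary element of $\R[x^2,y^2]$.
After polarization we conclude:
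\begin{itemize}
\item[$(*)$] if $k+2l>n$, a product of $k$ elements of $\tau'(L)$ and
$l$ elements of $\tau'(w^2\R[x^2,y^2])$ lies in $F_{k+l-1}$.
\end{itemize}

\emph{Step 3: admissible monomials span.} If $a$ is a Hermitian
operator on $V$, then $\exp\tau_V\log(1+ta)$ has degree at most
$\dim V$, by diagonalization. The same holds for a product of two
Hermitian operators, since it is conjugate to a Hermitian one when a
factor is positive definite. These statements are polynomial
identities, so they hold over any commutative $\R$-algebra.

We now choose $(L,\tau')$ and, where needed, $w$. In each case
$\tau'(wh)=0$ by Step 1.
\begin{itemize}
\item Cases 1 and 5. Take an eigenspace $V$ of $\eps$, and let $L$ be
the even polynomials in $x,y$. For $\tau_V$ the rank is at most
$\dim V$. In case 5 take $w=xy$.
\item Case 3. Take a joint eigenspace $V$, and let $L$ be the
polynomials in $x^2,y^2$. For $\tau_V$ the rank is at most $\dim V$.
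\item Case 4. Take an eigenspace $V$ of $\eps$ and the same $L$. The
operator $\eta$ makes $V$ a complex or quaternionic space, on which
$L$ acts by Hermitian operators. For $\frac12\tau_V$ the rank is at
most $\frac12\dim V$.
\item Case 6. Take an eigenspace $V$ of $\eta$, let $L$ be the
polynomials in $x,y^2$, and take $w=x$. For $\tau_V$ the rank is at
most $\dim V$.
\item Case 7. Take an eigenspace $V$ of $\eps$. Let $L$ be spanned by
the powers of $\eta x$ and the even polynomials in $x,y$, and take
$w=xy$. For $\tau_V$ the rank is at most $\frac12\dim E$.
\end{itemize}
In the last three cases we work with formal power series. As in Step
2, it suffices to check the rank for elements of $L$ that satisfy an
open condition on the lowest order terms.
\begin{itemize}
\item Cases 2 and 9. Let $L$ be the even polynomials in $x,y$. If the
quadratic part of $a\in L$ is positive definite, completing the
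square gives $a=a_1^2+a_2^2$ with odd power series $a_1,a_2$. The
operator $b=a_1+\eps a_2$ is Hermitian, anticommutes with $\eps$, and
satisfies $b^2=a$. Hence
$\tau\log(1+tb)=\frac12\tau\log(1-t^2a)$. So for $\frac12\tau$ the
rank is at most $\frac12\dim E$. In case 9 take $w=xy$.
\item Case 8. The Hermitian operators $X=\eta x$ and $Y=\eta'y$
anticommute and preserve an eigenspace $V$ of $\eta$. Let $L$ consist
of the elements $a=f_0+Xf_1+Yf_2+XYf_3$ with $f_i\in\R[x^2,y^2]$ and
$f_0(0)=0$. If $f_1(0)\ne0$, put $c=1+Yf_3/f_1$. Both $c^{-1}$ and
$ca$ are Hermitian, and $a$ is their product. So for $\tau_V$ the
rank is at most $\frac12\dim E$. Take $w=XY$.
\end{itemize}
Suppose that the cost of a monomial exceeds the size in some
coordinate. Comparison with the table shows that $(*)$ applies to the
product of those factors whose cost in that coordinate is non-zero.
So the monomial is a combination of monomials with fewer factors. By
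induction, admissible monomials span $B_E$.

\emph{Step 4: test points.} For each generator $p$ we construct a
commuting pair on a space whose size is the cost of $p$. At this pair
$p$ is non-zero, and any other generator of the same bidegree
vanishes.

Given data on a space $E'$ with $x=0$, define its \emph{$x$-double}
on $E'\oplus E'$ by $\eps\oplus(-\eps)$, $\eta\oplus\eta$ and
$y\oplus y$, with $x$ exchanging the summands. If $y=0$, define the
\emph{$y$-double} by $\eps\oplus(-\eps)$, $\eta\oplus(-\eta)$ and
$x\oplus x$, with $y$ exchanging the summands.

Start from an irreducible $E'$ with $x=y=0$, chosen in a component
where the cost of $p$ is non-zero.
\begin{itemize}
\item In cases 1 and 2, take the $x$-double and set $y=x$.
\item In cases 3, 5, 6 and 9 we have $\dim E'=1$. For the three
columns of the table, take respectively the $x$-double, the
$y$-double, and the $y$-double of the $x$-double.
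\item In case 4 we have $E'=\DD^2$, and some Hermitian involution
$\varrho$ of $E'$ anticommutes with $\eta$. Take the $x$-double and
set $y=(\varrho\oplus\varrho)x$.
\item In cases 7 and 8 we have $E'=\HH^2$, with $\eps$ and $\eta$
real matrices. For the first column take $(x,y)=(\eta,0)$, and for
the third take its $y$-double. For the second take $(0,i\eta')$ in
case 7 and $(0,\eta')$ in case 8.
\end{itemize}

\emph{Step 5: independence.} Let $\phi$ be a non-trivial linear
combination of admissible monomials. Among them choose
$p_1\cdots p_j$ with the largest number of factors, and let
$(a_i,b_i)$ be the bidegree of $p_i$. Let $(x_i,y_i)$ be the test
point of $p_i$. By admissibility, the direct sum of the pairs
$(s_ix_i,t_iy_i)$, extended by zero, is a commuting pair on $E$.

Evaluate $\phi$ at this pair, and take the coefficient of
$\prod s_i^{a_i}t_i^{b_i}$. Generators are additive under direct
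sums. So a monomial with at most $j$ factors contributes only if it
has exactly one factor for each summand, and by Step 4 it is then
$p_1\cdots p_j$. The contribution of this monomial is non-zero. Thus
$\phi$ is a non-zero function on commuting pairs, and $B_E$ has no
non-zero nilpotent element.
\end{proof}

\subsection{Proof of Theorem D}
By Proposition \ref{p:robust} we may assume that the pair is
classical. For a product of pairs, $M$ is the tensor product of the
modules of the factors. So we may assume that the pair is not a
product.

Choose a positive anti-involution of $\A$ commuting with $\dagger$
and $\sigma$. Its composition with $\dagger$ is an automorphism
$\theta$ of $\A$ which induces a Cartan involution. The ring $B$
depends only on $G(\C)$ with its two involutions, since
$K_\C=G(\C)^{\sigma,\theta}$. The group $G(\C)$ is a product of
groups $GL_n$, $O_n$ or $Sp_{2n}$, which $\sigma$ and $\theta$
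together permute transitively.

If $\sigma$ moves a factor, the complex pair is of group type, hence
nice. Otherwise there is one factor $G_1$, or there are two factors
exchanged by $\theta$. In the latter case both spaces $\q_\C^\pm$ are
identified with the $(-1)$-eigenspace of $\sigma$ in
$\operatorname{Lie}G_1$, and $K_\C$ with $G_1^\sigma$. If
$(G_1,\sigma)$ has type AI or CI it is nice, and if it has type AII
it is even. Proposition \ref{p:robust} covers these cases.

There remain the types AIII, BDI, CII and DIII. Pass to the real form
of $G_1$ for which $\sigma$ is a Cartan involution. It is $U(p,q)$,
$O(p,q)$, $Sp(p,q)$ or $O^*(2n)$. In Notation \ref{n:data} it is the
group $\{g\in GL_\DD(E):g^*\eps g=\eps\}$, and $\sigma$ is
conjugation by $\eps$. The $(-1)$-eigenspace of $\sigma$ in its Lie
algebra consists of the Hermitian operators that anticommute with
$\eps$. If there are two factors, we get $B=B_E\otimes\C$ with no
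$\eta$.

If there is one factor, $\theta$ is an automorphism of the real
algebra $\operatorname{End}_\DD(E)$ commuting with $\sigma$ and with
the adjoint. By the Skolem--Noether theorem, it is conjugation by a
unitary or antiunitary $\eta$ with $\eta^2=\pm1$ and
$\eta\eps=\pm\eps\eta$. If $\DD\ne\HH$ and $\eta$ anticommutes with
$\eps$, then $p=q$ and the pair is nice. Otherwise $B=B_E\otimes\C$
again. Proposition \ref{p:reduced} and Lemma \ref{l:laplace} now give
$T=0$. \qed

\subsection{Two pairs without density}\label{ss:examples}
We close with two examples which show that $T$ can be non-zero. Both
have rank one and we do not claim them as new; compare \cite{vD,Oc}.

For $(GL_3(\R),GL_2(\R)\times GL_1(\R))$ we have
$\q=\R^2\oplus(\R^2)^*$. The regular orbits are the level sets
$\langle v,v^*\rangle=c\ne0$. Each of them is a single orbit of the
subgroup $GL_2^+(\R)$ of matrices of positive determinant. Partial
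Fourier transform identifies $\Sc$ with the Schwartz space of
$\mathrm{Mat}_2(\R)$. The principal value of $1/\det$ then gives a
distribution on $\q$ which transforms under $GL_2(\R)$ by the sign of
the determinant. It is $GL_2^+(\R)$-invariant and is not a limit of
combinations of regular orbital integrals. So the condition
$H=G^\sigma$ is needed in Theorem A(i).

For $(F_{4(4)},Spin(5,4))$ the space $\q$ is the spin representation
$\R^{16}$. The regular orbits are the quadrics $Q=c\ne0$, so every
element of $\Io$ is invariant under $SO_0(8,8)$. The cone of pure
spinors carries a $Spin(5,5)$-invariant measure. This measure is
homogeneous of degree $8$, hence locally finite on $\q$. It is
$Spin(5,4)$-invariant, but its support has dimension $11$ and so is
not $SO_0(8,8)$-stable. Thus density fails for this pair.

\end{document}
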